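\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Hc}{{\check{H}}}
\newcommand{\Hh}{{\hat{H}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Veretennikov's theorem for SPDEs with multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove strong existence and pathwise uniqueness, from every initial value, for stochastic partial differential equations (SPDEs) with a bounded measurable drift and a Lipschitz continuous non-degenerate diffusion coefficient. The result covers systems of heat equations with multiplicative space-time white noise and nonlocal drifts, and it comes with dimension-free Lipschitz estimates in the initial value and in the drift. A counterexample shows that the smoothing exponent $1/2$ in the assumptions cannot be increased.
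\end{abstract}

\tableofcontents

\section{Introduction}

For simplicity this introduction is restricted to parabolic equations. Let $H$ and $U$ be separable real Hilbert spaces, let $W$ be a cylindrical Wiener process on $U$, let $A$ generate an analytic semigroup on $H$, and let $H_r$, $r\in\R$, be the associated fractional power spaces. Fix $T\in(0,\infty)$, $\theta\in[0,\frac12)$ and a globally Lipschitz continuous mapping $B\colon H\to HS(U,H_{-\theta})$. We consider the SPDE
\begin{equation}\label{eq:intro}
X_t=e^{At}x+\int_0^te^{A(t-r)}F(r,X_r)\,dr+\int_0^te^{A(t-r)}B(X_r)\,dW_r,\qquad t\in[0,T].
\end{equation}
The noise is called \emph{non-degenerate} if the operators $B(x)$ have measurable right inverses which are uniformly bounded from $H$ to $U$. The basic example is the system
\begin{equation}\label{eq:she}
dX_t(\xi)=\big[\partial_\xi^2X_t(\xi)+F(t,X_t)(\xi)\big]dt+b(\xi,X_t(\xi))\,dW_t(\xi),\qquad \xi\in(0,1),
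\end{equation}
with Dirichlet boundary conditions and $H=U=L^2((0,1),\R^m)$. Here the $m\times m$ matrix $b$ is Lipschitz continuous in its second argument, uniformly in $\xi$, with $b(\cdot,0)$ and $b^{-1}$ bounded.

For Lipschitz continuous $F$, Da Prato, Jentzen \& R\"ockner~\cite{DJR} developed a mild stochastic calculus for \eqref{eq:intro} and used it to estimate smooth functions of the solution. We ask what remains true when neither the drift nor the test function has any regularity. In finite dimensions the answer is classical. Veretennikov~\cite{Ver}, building on Zvonkin~\cite{Zvo}, proved that an equation with a bounded measurable drift and a bounded, Lipschitz continuous, non-degenerate diffusion coefficient has a unique strong solution.

In infinite dimensions the following is known. For \emph{additive} noise and self-adjoint $A$, Da Prato \& Flandoli~\cite{DF} treated H\"older continuous drifts, and Da Prato, Flandoli, Priola \& R\"ockner~\cite{DFPR} treated bounded measurable drifts for almost every initial value with respect to the Gaussian invariant measure. Addona, Bignamini, Orrieri \& Scarpa~\cite{ABOS} and Anzeletti, Butkovsky, Gerencs\'er \& Shaposhnikov~\cite{ABGS} have recently extended the H\"older theory considerably, again for additive noise. For \emph{multiplicative} noise, Wang~\cite{W16} proved pathwise uniqueness for Dini continuous drifts. There $B$ has to be smooth in the operator norm, which excludes the multiplication operators in \eqref{eq:she}. For \eqref{eq:she} with $m=1$ and a drift which acts pointwise, measurable drifts were treated by Gy\"ongy \& Pardoux~\cite{GP}, Bally, Gy\"ongy \& Pardoux~\cite{BGP} and Gy\"ongy~\cite{Gy}. These articles rest on comparison principles, which are not available for general systems or nonlocal drifts. Dareiotis, Holland \& L\^e~\cite{DHL} allow distributional pointwise drifts when $b$ is smooth. To the best of our knowledge, the literature contains no counterpart of Veretennikov's theorem for \eqref{eq:intro} with multiplicative noise.

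This article proves such a counterpart. Suppose that the noise is non-degenerate and that $F\colon[0,T]\times H\to H_{-\theta}$ is \emph{bounded and Borel measurable}. Theorem~\ref{thm:main} below shows that \eqref{eq:intro} has a pathwise unique, probabilistically strong solution $X^x$ for every $x\in H$, and that
\begin{align}
\|X^y_t-X^x_t\|_{L^2(\Omega;H)}&\le C\,\|y-x\|_H,\label{eq:introlip}\\
\Big\|\int_s^t f(r,X^y_r)-f(r,X^x_r)\,dr\Big\|_{L^2(\Omega;K)}&\le C\,\|f\|_\infty\,(t-s)^{1/2}\,\|y-x\|_H\label{eq:introdavie}
\end{align}
for every bounded Borel function $f$ with values in a separable Hilbert space $K$. The solution is also a Lipschitz continuous function of the drift. The operator $A$ need not be symmetric, $B$ need be neither bounded nor differentiable, and $F$ need not take values in the range of $B$. In the general setting of Section~\ref{sec:est} the semigroup need not be analytic either.

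We now describe the proof. For Brownian motion, \eqref{eq:introdavie} is the second moment case of an inequality of Davie~\cite{Dav}. The usual proofs of such inequalities, like Zvonkin's transformation, involve second derivatives of a transition semigroup. No such bounds are known for \eqref{eq:she} with Lipschitz continuous $b$. We use first order bounds only. On a short time interval the difference of two solutions is close to a fixed vector transported by $e^{At}$. An increment of the transition semigroup is therefore, up to a small error, again the transition semigroup applied to a bounded function, and a first order bound can be applied to it a second time. This gives a bounded contribution from each dyadic time scale, which is not yet summable. Our first order bound, however, involves the variance of the test function instead of its supremum, and the variances of different scales can be summed by martingale orthogonality. The resulting inequality improves the short time approximation from which we started, and an induction over scales closes the argument.

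Multiplicative noise brings an obstruction of its own, because it transfers the difference of two solutions to high frequencies, where a rough drift can detect it. In Theorem~\ref{thm:counter} we construct a Lipschitz continuous diffusion coefficient with \emph{constant covariance} and a bounded drift with two-dimensional range for which pathwise uniqueness fails. The equation with the same drift and additive noise of the same covariance is well posed. The example satisfies all our general assumptions, except that its smoothing exponent exceeds $\frac12$ by an arbitrarily small amount. We do not treat the exponent $\frac12$ itself.

\section{Estimates for mild solutions}\label{sec:est}

\subsection{Setting and assumptions}\label{sec:setting}

Fix $T\in(0,\infty)$, $L\in[1,\infty)$ and $\theta\in[0,\frac12)$, and put $\eps=\frac12-\theta$. Let $U$ and $\Hc\subset H\subset\Hh$ be separable real Hilbert spaces, where the embeddings are dense and have norm at most $L$. Let $(\Omega,\F,\P)$ carry a normal filtration $(\F_t)_{t\in[0,T]}$ and a cylindrical $(\F_t)$-Wiener process $W$ on $U$. The introduction corresponds to $\Hc=H$ and $\Hh=H_{-\theta}$.

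\begin{assumption}[Linear operator $A$]\label{as:A}
The operator $A$ generates a strongly continuous semigroup $S_t=e^{At}$ on $\Hh$, which restricts to strongly continuous semigroups on $H$ and $\Hc$. For $t\in(0,T]$ the norm of $S_t$ on each of the three spaces is at most $L$, and $\|S_t\|_{L(\Hh,\Hc)}\le Lt^{-\theta}$.
\end{assumption}

\begin{assumption}[Diffusion term $B$]\label{as:B}
The mapping $B\colon[0,T]\times H\to L(U,\Hh)$ is strongly measurable and satisfies
$\|B(t,x)-B(t,y)\|_{HS(U,\Hh)}\le L\|x-y\|_H$.
For some $\theta_0<\frac12$ we have $\sup_{r,t\in(0,T]}r^{\theta_0}\|S_rB(t,0)\|_{HS(U,H)}<\infty$.
\end{assumption}

\begin{assumption}[Non-degeneracy]\label{as:ND}
There is a strongly measurable $B^+\colon[0,T]\times H\to L(\Hc,U)$ with $\|B^+(t,x)\|\le L$ and $B(t,x)B^+(t,x)v=v$ for all $v\in\Hc$.
\end{assumption}

\begin{assumption}[Drift term $F$]\label{as:F}
The mapping $F\colon[0,T]\times H\to\Hh$ is Borel measurable and satisfies $\|F(t,x)\|_\Hh\le L$.
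\end{assumption}

These assumptions are in force until the end of Subsection~\ref{sec:main}. All times lie in $[0,T]$, and $\E_s=\E[\,\cdot\,|\F_s]$. The symbol $|\cdot|$ denotes the norm of $\Hc$, which is $\infty$ outside $\Hc$, and also the norm of an auxiliary separable Hilbert space $K$. We write $\|\xi\|_p=(\E|\xi|^p)^{1/p}$, and $\|\xi\|_{2,Z}$ for the norm of $L^2(\Omega;Z)$. The pair $(Z,a)$ always stands for $(\Hc,0)$ or $(\Hh,\theta)$. \emph{Constants denoted by $C,C_1,C_2,\dots$ depend only on $L$, $\theta$ and $T$.}

\subsection{Perturbed solution processes}

A \emph{regular drift} is a Borel mapping $G\colon[0,T]\times H\to\Hh$ which is bounded by $L$ and Lipschitz continuous in the second variable, uniformly in time. For the rest of this section we fix a regular drift $G$. Our goal is to prove estimates which do not involve its Lipschitz constant. Constants which may involve it are denoted by $C_G$.

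Let $\xi\in L^2(\Omega;H)$ be $\F_s$-measurable and let $e$ be a predictable process with $\sup_r\|e_r\|_{2,\Hh}<\infty$. By the fixed point argument and the factorization method (see Da Prato \& Zabczyk~\cite[Chapter~7]{DZ}), the equation
\begin{equation}\label{eq:pert}
Y_t=S_{t-s}\xi+\int_s^tS_{t-r}\big(G(r,Y_r)+e_r\big)dr+\int_s^tS_{t-r}B(r,Y_r)\,dW_r
\end{equation}
has a unique continuous adapted $H$-valued solution. We call it the \emph{solution with perturbation $e$}. For $e=0$ we denote it by $X^{s,\xi}$. The law of $X^{s,x}$ does not depend on the stochastic basis (see Ondrej\'at~\cite{Ond}). The flow property holds, and the conditional law of $(X^{s,\xi},X^{s,\xi'})$ given $\F_s$ is the law of $(X^{s,x},X^{s,y})$ evaluated at $(x,y)=(\xi,\xi')$. We use this without comment to apply estimates at random initial values. Put
\[
R_{s,t}(x,y)=X^{s,y}_t-X^{s,x}_t-S_{t-s}(y-x).
\]
Subtracting the mild equations and using the Burkholder--Davis--Gundy inequality and Gronwall's lemma with the integrable kernel $(t-r)^{-2\theta}$ (see Henry~\cite[Section~7.1]{Hen}) gives
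\begin{gather}
\|X^{s,y}_t-X^{s,x}_t\|_4\le C_G(t-s)^{-a}\|y-x\|_Z,\qquad
\|R_{s,t}(x,y)\|_2\le C_G(t-s)^\eps|y-x|,\label{eq:std1}\\
\|Y_u-X^{r,Y_r}_u\|_2\le C_G(u-r)^{1-\theta}\sup\nolimits_v\|e_v\|_{2,\Hh},\qquad s\le r\le u.\label{eq:std2}
\end{gather}

The next lemma is a derivative-free form of the Alekseev--Gr\"obner formula. As in the proof of the mild It\^o formula in \cite{DJR}, the process is transported to a fixed terminal time, here by the solution flow instead of the semigroup.

\begin{lemma}[Perturbations of the drift]\label{lem:pert}
Let $s<t$ and suppose that $\|R_{r,t}(x,y)\|_2\le\kappa(t-r)^{-a}\|y-x\|_Z$ for all $r\in[s,t)$ and all $x,y\in H$ with $y-x\in Z$. If $Y$ solves \eqref{eq:pert} and $\sup_r\|e_r\|_{2,Z}<\infty$, then
\[
\Big\|Y_t-X^{s,Y_s}_t-\int_s^tS_{t-r}e_r\,dr\Big\|_2\le2L\kappa\int_s^t(t-r)^{-a}\|e_r\|_{2,Z}\,dr.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pert}]
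Let $\eta=(t-s)/n$ and $t_i=s+i\eta$. For $1\le i\le n$ put
\[
\xi_i=X_{t_i}^{t_{i-1},Y_{t_{i-1}}},\qquad v_i=\int_{t_{i-1}}^{t_i}S_{t_i-r}e_r\,dr,\qquad \rho_i=Y_{t_i}-\xi_i-v_i.
\]
The term $\rho_i$ consists of the convolutions of differences of $G$ and of $B$ over one step. By \eqref{eq:std2}, $\|\rho_i\|_{2,\Hh}=O(\eta^{1+\eps})$ and $\|\rho_i\|_2=O(\eta^{1-\theta})$, uniformly in $i$. The flow property gives
\[
Y_t-X^{s,Y_s}_t=\sum_{i=1}^n\Big[S_{t-t_i}v_i+R_{t_i,t}(\xi_i,\xi_i+v_i)+\big(X^{t_i,\xi_i+v_i+\rho_i}_t-X^{t_i,\xi_i+v_i}_t\big)\Big].
\]
The first terms add up to $\int_s^tS_{t-r}e_r\,dr$. The second term vanishes for $i=n$. For $i<n$ its norm is at most $L\kappa(t-t_i)^{-a}\int_{t_{i-1}}^{t_i}\|e_r\|_{2,Z}\,dr$, and $(t-t_i)^{-a}\le2(t-r)^{-a}$ on this interval. By \eqref{eq:std1} with $Z=\Hh$, the norms of the third terms add up to $O(\eta^\eps+\eta^{1-\theta})$. Now let $n\to\infty$.
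\end{proof}

\begin{definition}\label{def:P}
For $\delta>0$ we say that \emph{property $(P_\delta)$} holds if
\[
\|R_{s,t}(x,y)\|_2\le\big((t-s)/\delta\big)^\eps\,|y-x|
\]
whenever $0<t-s\le\delta$ and $x,y\in H$ with $y-x\in\Hc$.
\end{definition}

By \eqref{eq:std1}, $(P_\delta)$ holds for all sufficiently small $\delta$, depending on $G$. In Subsection~\ref{sec:uniform} we remove this dependence.

\subsection{Regularity of the transition probabilities}

We write $\P_\xi$ for the law of $\xi$ and $\Ent$ for the relative entropy. The following argument is a coupling by change of measure in the spirit of Wang~\cite{W11}. For Lipschitz continuous drifts, related entropy bounds were proved by Wang \& Zhang~\cite{WZ}.

\begin{lemma}[Entropy estimate]\label{lem:ent}
Assume $(P_\delta)$ and define $c\in(0,1)$ by $(1+2L^2)c^\eps=\frac14$. Let $Y$ solve \eqref{eq:pert} and satisfy $\|Y_u-X^{r,Y_r}_u\|_2\le\Lambda(u-r)^{1-\theta}$ for $s\le r\le u\le t$. Then, for all $y\in H$ and $0<\tau\le\min\{c\delta,t-s\}$,
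\[
\Ent\big(\P_{Y_t}\,\big|\,\P_{X^{s,y}_t}\big)\le C\tau^{-1}\|Y_{t-\tau}-X^{s,y}_{t-\tau}\|_2^2+C\Lambda^2.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ent}]
We may assume that the right-hand side is finite. Let $t_k=t-2^{-k}\tau$. Put $\tilde Y=X^{s,y}$ on $[s,t_0]$, and continue $\tilde Y$ on $(t_k,t_{k+1}]$ as the solution with perturbation
\[
\tilde e_r=(t_{k+1}-t_k)^{-1}S_{r-t_k}\Delta_k,\qquad\Delta_k=Y_{t_k}-\tilde Y_{t_k}.
\]
Then $\int_{t_k}^{t_{k+1}}S_{t_{k+1}-r}\tilde e_r\,dr=S_{t_{k+1}-t_k}\Delta_k$, and
\[
\Delta_{k+1}=\big[Y_{t_{k+1}}-X_{t_{k+1}}^{t_k,Y_{t_k}}\big]+R_{t_k,t_{k+1}}(\tilde Y_{t_k},Y_{t_k})
-\big[\tilde Y_{t_{k+1}}-X_{t_{k+1}}^{t_k,\tilde Y_{t_k}}-S_{t_{k+1}-t_k}\Delta_k\big].
\]
Property $(P_\delta)$ and Lemma~\ref{lem:pert} with $Z=\Hc$ and $\kappa=c^\eps$ give $\|\Delta_{k+1}\|_2\le\Lambda(2^{-k}\tau)^{1-\theta}+\frac14\|\Delta_k\|_2$. Hence $\|\Delta_k\|_2\le C2^{-k(1-\theta)}(\|\Delta_0\|_2+\Lambda\tau^{1-\theta})$. Since $\theta<\frac12$,
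\begin{equation}\label{eq:energy}
\E\int_{t_0}^t|\tilde e_r|^2dr\le C\tau^{-1}\sum_{k\ge0}2^k\|\Delta_k\|_2^2\le C\tau^{-1}\|\Delta_0\|_2^2+C\Lambda^2.
\end{equation}
Let $\tilde Y^n$ be the process obtained by switching off the perturbation after time $t_n$. Then
\[
\|\tilde Y^n_t-Y_t\|_2\le C\|\Delta_n\|_2+\Lambda(t-t_n)^{1-\theta}\to0.
\]
Put $u_r=1_{(t_0,t_n]}(r)B^+(r,\tilde Y_r)\tilde e_r$. On each interval $(t_k,t_{k+1}]$ this process is bounded by an $\F_{t_k}$-measurable random variable. Therefore $d\mathbb Q=\exp(-\int\langle u,dW\rangle-\frac12\int\|u\|_U^2\,dr)\,d\P$ is a probability measure. By Girsanov's theorem, the law of $\tilde Y^n_t$ under $\mathbb Q$ is $\P_{X^{s,y}_t}$. Thus
\[
\Ent\big(\P_{\tilde Y^n_t}\,\big|\,\P_{X^{s,y}_t}\big)\le\Ent(\P\,|\,\mathbb Q)=\tfrac12\,\E\int_{t_0}^{t_n}\|u_r\|_U^2\,dr.
\]
Inequality \eqref{eq:energy} and the lower semicontinuity of the entropy under weak convergence finish the proof.
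\end{proof}

\begin{cor}[First order estimate]\label{cor:grad}
Assume $(P_\delta)$. Let $0<t-s\le\delta$ and let $\Phi\colon C([t,T],H)\to K$ be bounded and Borel measurable. For $x,y\in H$ with $y-x\in\Hc$ put $\eta=(t-s)^{-1/2}|y-x|$. Then
\begin{equation}\label{eq:grad}
\big|\E\Phi(X^{s,y})-\E\Phi(X^{s,x})\big|\le C\eta\Big(\big\|\Phi(X^{s,x})-\E\Phi(X^{s,x})\big\|_2+\min\{\eta,1\}\|\Phi\|_\infty\Big).
\end{equation}
In particular, the left-hand side is at most $C\eta\|\Phi\|_\infty$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:grad}]
The case $\eta\ge1$ is trivial. Let $p_x$ and $p_y$ be densities of the laws of $X^{s,x}_t$ and $X^{s,y}_t$ with respect to a common measure. The squared Hellinger distance is at most the relative entropy. So Lemma~\ref{lem:ent} with $Y=X^{s,x}$, $\Lambda=0$ and $\tau=c(t-s)$ gives $\int(\sqrt{p_y}-\sqrt{p_x})^2\le C\eta^2$. Integrate the function $\varphi(z)=\E\Phi(X^{t,z})-\E\Phi(X^{s,x})$ against
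\[
p_y-p_x=2\sqrt{p_x}\,(\sqrt{p_y}-\sqrt{p_x})+(\sqrt{p_y}-\sqrt{p_x})^2.
\]
The Cauchy--Schwarz inequality and Jensen's inequality then give \eqref{eq:grad}.
\end{proof}

\subsection{A Davie type inequality}

The next proposition is the central step of this article.

\begin{prop}\label{prop:davie}
Assume $(P_\delta)$. Let $f\colon[0,T]\times H\to K$ be bounded, Borel measurable and Lipschitz continuous in the second variable, uniformly in time. Then
\[
\Big\|\int_s^tf(r,X^{s,y}_r)-f(r,X^{s,x}_r)\,dr\Big\|_2\le C\|f\|_\infty(t-s)^{1/2}|y-x|
\]
whenever $0<t-s\le\delta$ and $x,y\in H$ with $y-x\in\Hc$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:davie}]
Assume $\|f\|_\infty\le1$. For an interval $I$ and a path $w$ put $\Phi_I(w)=\int_If(r,w_r)\,dr$. Let $D$ be the smallest constant such that
\begin{equation}\label{eq:D}
\|\Phi_Q(X^{p,x+h})-\Phi_Q(X^{p,x})\|_2\le D\tau^{1/2}|h|,\qquad Q=(p+\tau,p+2\tau],
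\end{equation}
for all $x\in H$, $h\in\Hc$, $0<2\tau\le\delta$ and $0\le p\le T-2\tau$. It is finite because $f$ is Lipschitz continuous. It suffices to show that $D\le C$, since we can then sum \eqref{eq:D} over $\tau=2^{-k}(t-s)$, $k\ge1$, with $p=s$.

Fix $p,\tau,x,h$ and write $X=X^{p,x}$, $Y=X^{p,x+h}$ and $d=Y-X$. By $(P_\delta)$,
\begin{equation}\label{eq:frozen}
\|d_t\|_2\le C|h|,\qquad \E_s|d_t-S_{t-s}d_s|^2\le\big((t-s)/\tau\big)^{2\eps}|d_s|^2,\qquad p\le s\le t\le p+2\tau.
\end{equation}
Let $\D_k$ be the partition of $Q$ into $2^k$ left-open intervals of length $\ell_k=2^{-k}\tau$, and let $b_k=2^{-k/2}\tau$. For $I\in\D_k$ put
\[
I^-=\inf I-\ell_k,\qquad \Gamma_I=\Phi_I(Y)-\Phi_I(X),\qquad M_I=\Phi_I(X)-\E_{I^-}\Phi_I(X).
\]
For $I,J\in\D_k$ write $I\prec J$ if $I$ lies to the left of $J$, the two intervals are not adjacent, and their parents in $\D_{k-1}$ are adjacent. In this case $k\ge2$ and $\inf J-\inf I\in\{2\ell_k,3\ell_k\}$. The square $Q\times Q$ is partitioned by the sets $I\times J$ and $J\times I$ with $I\prec J$ of level at most $n$, together with the products of equal or adjacent intervals of level $n$. Hence
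\begin{equation}\label{eq:whitney}
\|\Gamma_Q\|_2^2\le2\sum_{k=2}^n\ \sum_{I\prec J\text{ in }\D_k}\big|\E\langle\Gamma_I,\Gamma_J\rangle\big|+C\operatorname{Lip}(f)^2\,2^{-n}|h|^2.
\end{equation}

\emph{Step 1: one pair of intervals.} Fix $I\prec J$ in $\D_k$, write $\ell=\ell_k$ and $q=2^{-\eps k/2}$, and put
\[
s=\inf I-b_k,\qquad t_1=I^-,\qquad t_2=\sup I,\qquad t_3=\inf J-\ell/2.
\]
Since $2\ell\le b_k\le\tau/2$, we have $s\ge p$, $t_1-s\ge b_k/2$, $t_3-t_2\ge\ell/2$ and $t_3-s\le3b_k$. We claim that
\begin{equation}\label{eq:pair}
\big|\E_s\langle\Gamma_I,\Gamma_J\rangle\big|\le C\ell^{-1}|d_s|^2\,\E_s\big[|M_I|^2+|M_J|^2\big]+C(1+D)\big(q\ell|d_s|^2+\ell^{1/2}|d_s|^3\big).
\end{equation}
In the rest of this step all expectations and norms are conditional on $\F_s$, so that $X_s$ and $Y_s$ are fixed points of $H$. Put
\[
\varrho=|d_s|,\qquad\bar q=q+\min\{\ell^{-1/2}\varrho,1\}\le2,\qquad m_I=\|M_I\|_2\le\ell,\qquad m_J=\|M_J\|_2\le\ell.
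\]
Let $t\in[s,t_3]$ and $g(z)=\E\Phi(X^{t,z})$, where $\Phi$ is a bounded functional of the path on $[t+\ell/2,T]$. Corollary~\ref{cor:grad} and \eqref{eq:frozen} give
\begin{align}
\|g(Y_t)-g(X_t+S_{t-s}d_s)\|_2&\le C\ell^{-1/2}\varrho\,q\,\|\Phi\|_\infty,\label{eq:g1}\\
\|g(X_t+S_{t-s}d_s)-g(X_t)\|_2&\le C\ell^{-1/2}\varrho\,\big(\|\Phi(X)-\E_t\Phi(X)\|_2+\bar q\,\|\Phi\|_\infty\big).\label{eq:g2}
\end{align}
With the fixed vector $v=S_{t_3-s}d_s$ define
\begin{align*}
u_I(z)&=\E\Phi_I(X^{t_1,z}),& u_J(z)&=\E\Phi_J(X^{t_3,z}),\\
\psi(z)&=u_J(z+v)-u_J(z),&\Psi(z)&=\E\psi(X^{t_2,z}_{t_3}).
\end{align*}
Corollary~\ref{cor:grad} shows that $\|\Psi\|_\infty\le\|\psi\|_\infty\le C\ell^{1/2}\varrho$. We apply \eqref{eq:g1} and \eqref{eq:g2} to $u_I$ at time $t_1$, to $u_J$ at time $t_3\ge J^-$, and then to $\Psi$ at time $t_2$. This yields
\begin{align}
\|u_I(Y_{t_1})-u_I(X_{t_1})\|_2&\le C\ell^{-1/2}\varrho\,(m_I+\bar q\ell),\label{eq:a}\\
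\|\Psi(X_{t_2})\|_2\le\|\psi(X_{t_3})\|_2&\le C\ell^{-1/2}\varrho\,(m_J+\bar q\ell),\label{eq:b}\\
\|\Psi(Y_{t_2})-\Psi(X_{t_2})\|_2&\le C\ell^{-1}\varrho^2\,(m_J+\bar q\ell).\label{eq:c}
\end{align}
Inequality \eqref{eq:c} is our substitute for a bound on second derivatives. Moreover, \eqref{eq:D} with initial time $t_1$ gives $\|\Gamma_I\|_2\le\min\{CD\ell^{1/2}\varrho,2\ell\}$.

Put $M_I'=\Phi_I(Y)-u_I(Y_{t_1})$, so that $\Gamma_I=M_I'-M_I+u_I(Y_{t_1})-u_I(X_{t_1})$. Conditioning first on $\F_{t_3}$ and then on $\F_{t_2}$, we obtain $\E\langle\Gamma_I,\Gamma_J\rangle=T_0+\E\langle\Gamma_I,\Psi(X_{t_2})\rangle=T_0+T_1+T_2-T_3$, where
\begin{align*}
T_0&=\E\langle\Gamma_I,u_J(Y_{t_3})-u_J(X_{t_3}+v)\rangle,&
T_1&=\E\langle u_I(Y_{t_1})-u_I(X_{t_1}),\Psi(X_{t_2})\rangle,\\
T_2&=\E\langle M_I',\Psi(Y_{t_2})\rangle-\E\langle M_I,\Psi(X_{t_2})\rangle,&
T_3&=\E\langle M_I',\Psi(Y_{t_2})-\Psi(X_{t_2})\rangle.
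\end{align*}
By \eqref{eq:g1}, $|T_0|\le CDq\ell\varrho^2$. The term $T_2$ compares the expectations, for $Y$ and for $X$, of one functional of the path on $[t_1,T]$, and this functional is bounded by $C\ell^{3/2}\varrho$. Corollary~\ref{cor:grad} on $[s,t_1]$ gives
\[
|T_2|\le Cb_k^{-1/2}\ell^{3/2}\varrho^2=C2^{-k/4}\ell\varrho^2\le Cq\ell\varrho^2.
\]
Finally, $M'_I-M_I=\Gamma_I-\E_{t_1}\Gamma_I$, whence $\|M_I'\|_2\le m_I+C(1+D)\bar q\ell$. So \eqref{eq:a}--\eqref{eq:c} imply
\[
|T_1|+|T_3|\le C\ell^{-1}\varrho^2\big(m_I+(1+D)\bar q\ell\big)(m_J+\bar q\ell)\le C\ell^{-1}\varrho^2m_Im_J+C(1+D)\bar q\ell\varrho^2.
\]
This proves \eqref{eq:pair}.

\emph{Step 2: summation of the variances.} Fix $i\in\{0,2,3\}$. For $I\in\D_k$, $k\ge2$, put $\sigma(I)=\max\{p,\inf I-b_k-i\ell_k\}\le I^-$. We claim that
\begin{equation}\label{eq:square}
\sum_{k\ge2}\ \sum_{I\in\D_k}\ell_k^{-1}\,\E\big[|d_{\sigma(I)}|^2|M_I|^2\big]\le C\tau|h|^2.
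\end{equation}
We combine a dyadic martingale decomposition, as in L\^e's stochastic sewing lemma~\cite{Le}, with the martingale proof of Carleson's embedding theorem.

For $r\in Q$ let $I_k(r)$ be the interval of $\D_k$ which contains $r$. The sequences $r_k=I_k(r)^-$ and $\sigma_k=\sigma(I_k(r))$ are non-decreasing and tend to $r$. Put $N_j(r)=(\E_{r_{j+1}}-\E_{r_j})f(r,X_r)$. Since $X$ is continuous, martingale convergence gives $M_I=\sum_{j\ge k}\int_IN_j(r)\,dr$ for $I\in\D_k$.

For $I'\in\D_j$ the integral $\int_{I'}N_j(r)\,dr$ is $\F_{\inf I'}$-measurable and is centered given $\F_{\inf I'-\ell_j}$. For fixed $j\ge k$ these integrals, with $I'\subset I$, are therefore orthogonal conditionally on $\F_{I^-}$. Hence
\[
\E_{I^-}\Big|\int_IN_j(r)\,dr\Big|^2\le\ell_j\int_I\E_{I^-}|N_j(r)|^2dr.
\]
The Cauchy--Schwarz inequality in $j$ now gives
\[
\ell_k^{-1}\,\E\big[|d_{\sigma(I)}|^2|M_I|^2\big]\le C\sum_{j\ge k}2^{-(j-k)/2}\int_I\E\big[|d_{\sigma(I)}|^2|N_j(r)|^2\big]dr.
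\]
Put $w_1(r)=0$ and $w_j(r)=\max_{2\le k\le j}|d_{\sigma_k}|^2$. Then the left-hand side of \eqref{eq:square} is at most $C\int_Q\sum_{j\ge2}\E[w_j(r)|N_j(r)|^2]\,dr$. For fixed $r$ the variable $w_k$ is $\F_{r_k}$-measurable, and $\E_{r_k}\sum_{j\ge k}|N_j|^2\le1$ because $|f|\le1$. Thus
\[
\sum_{j\ge2}\E\big[w_j|N_j|^2\big]=\sum_{k\ge2}\E\Big[(w_k-w_{k-1})\sum_{j\ge k}|N_j|^2\Big]\le\E\sup_{k\ge2}|d_{\sigma_k}|^2.
\]
Telescoping along the semigroup shows that
\[
\sup_{k\ge2}|d_{\sigma_k}|\le L|d_{\sigma_2}|+L\sum_{j\ge2}|d_{\sigma_{j+1}}-S_{\sigma_{j+1}-\sigma_j}d_{\sigma_j}|.
\]
Since $\sigma_{j+1}-\sigma_j\le r-\sigma_j\le3b_j$, \eqref{eq:frozen} bounds the $L^2$-norm of the right-hand side by $C|h|$. This proves \eqref{eq:square}.

\emph{Step 3: conclusion.} The time $s$ in \eqref{eq:pair} equals $\sigma(I)$ for $i=0$, and it equals $\sigma(J)$ for $i=2$ or $i=3$. Each $I$ has at most two partners $J\succ I$. Take expectations in \eqref{eq:pair} and insert the result into \eqref{eq:whitney}. By \eqref{eq:std1}, $\E|d_s|^3\le C_G|h|^3$. Together with \eqref{eq:square} this gives, for fixed $n$,
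\[
\limsup_{|h|\to0}\frac{\|\Gamma_Q\|_2^2}{|h|^2}\le C\tau+C(1+D)\tau\sum_{k\ge2}2^{-\eps k/2}+C\operatorname{Lip}(f)^2\,2^{-n}.
\]
Let $n\to\infty$. At every $x\in H$, the local Lipschitz constant of $x\mapsto\Phi_Q(X^{p,x})\in L^2(\Omega;K)$ in the directions of $\Hc$ is then at most $(C(1+D)\tau)^{1/2}$. Following line segments, we see that this is also a global Lipschitz bound in these directions. Hence $D^2\le C(1+D)$, and since $D$ is finite, $D\le C$.
\end{proof}

\subsection{Estimates uniform in the drift}\label{sec:uniform}

\begin{prop}\label{prop:apriori}
There is $\delta_0>0$, depending only on $L$, $\theta$ and $T$, such that $(P_{\delta_0})$ holds for every regular drift. Moreover, for all $s<t$, all $x,y\in H$ and every solution $Y$ of \eqref{eq:pert},
\begin{align}
\|X^{s,y}_t-X^{s,x}_t\|_2&\le C(t-s)^{-a}\|y-x\|_Z,\label{eq:lip}\\
\|Y_t-X^{s,Y_s}_t\|_2&\le C\int_s^t(t-r)^{-\theta}\|e_r\|_{2,\Hh}\,dr.\label{eq:stab}
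\end{align}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Assume $(P_\delta)$ and let $\tau=t-s\le\delta$. Suppose that $\|X^{s,y}_r-X^{s,x}_r\|_2\le N(r-s)^{-a}$ for $r\in(s,t]$. We first show that
\begin{equation}\label{eq:improve}
\|R_{s,t}(x,y)\|_2\le C_1N\tau^{\eps-a}.
\end{equation}
The stochastic integral in $R_{s,t}(x,y)$ has norm at most $CN(\int_s^t(t-r)^{-2\theta}(r-s)^{-2a}dr)^{1/2}\le CN\tau^{\eps-a}$. For the drift integral we split $(s,t)$ into the intervals $(s+\ell,s+2\ell]$ and $(t-2\ell,t-\ell]$ with $\ell=2^{-k}\tau$, $k\ge2$. On each such interval $I$ we apply Proposition~\ref{prop:davie}, starting at $\inf I$, with $K=\Hc$ and $f(r,z)=1_I(r)S_{t-r}G(r,z)$. The two kinds of intervals contribute at most $CN\tau^{-\theta}\ell^{1/2-a}$ and $CN\tau^{-a}\ell^{1/2-\theta}$, respectively. Summing over $k$ gives \eqref{eq:improve}.

By $(P_\delta)$ we may take $a=0$ and $N=(L+1)|y-x|$. For $t-s\le2\delta$ and $m=(s+t)/2$ we have
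\[
R_{s,t}(x,y)=R_{m,t}(X^{s,x}_m,X^{s,y}_m)+S_{t-m}R_{s,m}(x,y),
\]
and therefore $\|R_{s,t}(x,y)\|_2\le C_2(t-s)^\eps|y-x|$. Choose $\delta_0$ with $\max\{2C_1,C_2\}\,\delta_0^\eps\le1$. We have shown that $(P_\delta)$ implies $(P_{2\delta})$ whenever $2\delta\le\delta_0$. By \eqref{eq:std1}, $(P_{2^{-n}\delta_0})$ holds for large $n$. Hence $(P_{\delta_0})$ holds, and the flow property gives \eqref{eq:lip} for $Z=\Hc$.

For $Z=\Hh$ let $N=\sup_{0<r-s\le\delta_0}(r-s)^\theta\|X^{s,y}_r-X^{s,x}_r\|_2$, which is finite by \eqref{eq:std1}. Then \eqref{eq:improve} gives $N\le L\|y-x\|_\Hh+N/2$. This proves \eqref{eq:lip} for $t-s\le\delta_0$, and the case $Z=\Hc$ extends it to all times. Finally, \eqref{eq:lip} shows that Lemma~\ref{lem:pert} applies with $Z=\Hh$ and $\kappa=C$, which gives \eqref{eq:stab}.
\end{proof}

\section{SPDEs with measurable drift}

\subsection{Existence, uniqueness and stability}\label{sec:main}

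For $x\in H$ let $\Y(x)$ be the set of continuous adapted $H$-valued processes $Y$ such that
\begin{equation}\label{eq:class}
Y_t=S_tx+\int_0^tS_{t-r}\phi_r\,dr+\int_0^tS_{t-r}B(r,Y_r)\,dW_r
\end{equation}
$\P$-a.s.\ for all $t\in[0,T]$, for some predictable $\phi$ with $\|\phi_r\|_\Hh\le L$. In the terminology of \cite{DJR}, $\phi$ is the \emph{mild drift} of $Y$. A \emph{solution with drift $F$ and initial value $x$} is a continuous adapted process which satisfies \eqref{eq:class} with $\phi_r=F(r,Y_r)$.

\begin{theorem}[Veretennikov's theorem for SPDEs]\label{thm:main}
Let Assumptions~\ref{as:A}--\ref{as:F} hold. On every stochastic basis and for every $x\in H$ there is a solution $X^x$ with drift $F$ and initial value $x$. It is unique up to indistinguishability and adapted to the augmented filtration of $W$. Moreover, the following estimates hold with a constant $C$ which depends only on $L$, $\theta$ and $T$.
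\begin{enumerate}
\item[(i)] For all $x,y\in H$ and $t\in(0,T]$,
\[
\|X^y_t-X^x_t\|_{L^2(\Omega;\Hc)}\le C\min\big\{\|y-x\|_\Hc,\ t^{-\theta}\|y-x\|_\Hh\big\}.
\]
\item[(ii)] For every $Y\in\Y(x)$ with mild drift $\phi$ and all $t\in[0,T]$,
\[
\|Y_t-X^x_t\|_{L^2(\Omega;\Hc)}\le C\int_0^t(t-r)^{-\theta}\|\phi_r-F(r,Y_r)\|_{L^2(\Omega;\Hh)}\,dr.
\]
\item[(iii)] For every bounded Borel function $f\colon[0,T]\times H\to K$, all $s<t$ and all $x,y\in H$ with $y-x\in\Hc$,
\[
\Big\|\int_s^tf(r,X^y_r)-f(r,X^x_r)\,dr\Big\|_{L^2(\Omega;K)}\le C\|f\|_\infty(t-s)^{1/2}\|y-x\|_\Hc.
\]
\end{enumerate}
\end{theorem}

By (ii), the solution is a Lipschitz continuous function of $F$ in the supremum norm. We give three examples before the proof.

\begin{example}[Systems with space-time white noise]
For \eqref{eq:she} take $\Hc=H=U=L^2((0,1),\R^m)$ and $\Hh=H_{-\theta}$ with $\theta\in(\frac14,\frac12)$. The eigenfunctions of the Dirichlet Laplacian are uniformly bounded and $\sum_kk^{-4\theta}<\infty$. So multiplication by a matrix field $g$ has norm at most a constant times $\|g\|_{L^2}$ in $HS(U,\Hh)$. This gives Assumption~\ref{as:B}, and $B^+$ is multiplication by $b^{-1}$. The theorem applies to $F(t,x)(\xi)=f(t,\xi,x(\xi))$ with $f$ bounded and Borel measurable, and to arbitrary bounded Borel nonlocal drifts. It also applies to a point source whose position is any Borel function of the current profile, since Dirac measures form a bounded set in $H_{-\theta}$.
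\end{example}

\begin{example}[General semigroups]
Let $S$ be a strongly continuous semigroup on $H=U$ with $\int_0^Tt^{2\theta-1}\|S_t\|_{HS}^2\,dt<\infty$ for some $\theta\in(0,\frac12)$. Let $B\colon H\to L(H)$ be Lipschitz continuous with uniformly bounded inverse. Hypotheses of this type underlie the strong Feller theorem of Peszat \& Zabczyk~\cite{PZ}. Take $\Hc=H$ and let $\Hh$ be the completion of $H$ in the norm given by $\|v\|_\Hh^2=\int_0^Tt^{2\theta-1}\|S_tv\|_H^2\,dt$. Assumption~\ref{as:A} follows from $\|S_tv\|_H\le\|S_{t-r}\|\,\|S_rv\|_H$ for $r\le t$. Assumption~\ref{as:B} follows because the embedding $H\subset\Hh$ is Hilbert--Schmidt. So the theorem applies to every bounded Borel drift with values in $H$.
\end{example}

\begin{example}[Finite dimensions]
For $\Hc=H=\Hh=\R^d$, $A=0$ and $\theta=0$ we recover Veretennikov's theorem. The constant in (i)--(iii) does not depend on $d$.
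\end{example}

The passage from regular to measurable drifts rests on the next lemma. Let $\mu^x_t$ be the law at time $t$ of the solution with drift zero and initial value $x$.

\begin{lemma}[Uniform absolute continuity]\label{lem:ac}
Let $g_n\colon[0,T]\times H\to[0,M]$ be Borel functions with $\int_0^T\int_Hg_n(t,z)\,\mu^x_t(dz)\,dt\to0$. Then $\sup_{Y\in\Y(x)}\E\int_0^Tg_n(t,Y_t)\,dt\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ac}]
Every $Y\in\Y(x)$ solves \eqref{eq:pert} with $G=0$ and $e=\phi$. By \eqref{eq:std2}, Lemma~\ref{lem:ent} applies with $\Lambda=C$, $s=0$, $y=x$ and $\tau=\min\{c\delta_0,t\}$. It gives $\Ent(\P_{Y_t}|\mu^x_t)\le C$ for all $t\in(0,T]$. For $\lambda>0$ the entropy inequality yields
\[
\E g_n(t,Y_t)\le\frac1\lambda\Big(C+\log\int_He^{\lambda g_n(t,z)}\mu^x_t(dz)\Big)\le\frac C\lambda+e^{\lambda M}\int_Hg_n(t,z)\,\mu^x_t(dz).
\]
Integrate over $t$, let $n\to\infty$ and then let $\lambda\to\infty$.
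\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x,y\in H$ and put $\nu(dt,dz)=(\mu^x_t+\mu^y_t)(dz)\,dt$. Bounded Lipschitz continuous functions are dense in $L^2(\nu;\Hh)$. After projecting their values onto the ball of radius $L$, we obtain regular drifts $G_n$ with $G_n\to F$ in $L^2(\nu;\Hh)$. Write $\|\cdot\|_*$ for the norm of $L^2([0,T]\times\Omega;\Hh)$. Lemma~\ref{lem:ac} shows that
\begin{equation}\label{eq:approx}
\eta_n:=\sup_{Y\in\Y(x)\cup\Y(y)}\|G_n(\cdot,Y)-F(\cdot,Y)\|_*\to0.
\end{equation}

Let $X^n\in\Y(x)$ be the solution with drift $G_n$. The process $X^m$ solves \eqref{eq:pert} with $G=G_n$ and $e=(G_m-G_n)(\cdot,X^m)$. By \eqref{eq:stab} and $\theta<\frac12$, we get $\sup_t\|X^m_t-X^n_t\|_2\le C(\eta_m+\eta_n)$. The mild drifts $\phi^n=G_n(\cdot,X^n)$ satisfy
\[
\|\phi^n-\phi^m\|_*\le\eta_n+\eta_m+2\eta_j+\|G_j(\cdot,X^n)-G_j(\cdot,X^m)\|_*
\]
for every $j$. Hence they converge to a process $\phi^\infty$ which is bounded by $L$ and predictable for the augmented filtration of $W$. Let $X^x\in\Y(x)$ be the solution of \eqref{eq:class} with mild drift $\phi^\infty$. It is adapted to this filtration, and Gronwall's lemma gives $\sup_t\|X^n_t-X^x_t\|_2\to0$. Letting $n\to\infty$ in $\|\phi^n-G_j(\cdot,X^n)\|_*\le\eta_n+\eta_j$, we find that $\|\phi^\infty-F(\cdot,X^x)\|_*\le2\eta_j$ for every $j$. Thus $X^x$ is a solution with drift $F$.

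Any $Y\in\Y(x)$ solves \eqref{eq:pert} with $G=G_n$ and $e=\phi-G_n(\cdot,Y)$. So \eqref{eq:stab} and \eqref{eq:approx} give (ii), and (ii) implies uniqueness. The same sequence $(G_n)$ serves for the initial value $y$, and therefore \eqref{eq:lip} gives (i).

For (iii), first let $f$ be Lipschitz continuous. Split $[s,t]$ into at most $\lceil T/\delta_0\rceil$ intervals of length at most $\delta_0$. Propositions~\ref{prop:davie} and \ref{prop:apriori} then give (iii) for the drifts $G_n$, and we let $n\to\infty$. A general $f$ is a limit in $L^2(\nu;K)$ of Lipschitz continuous functions bounded by $\|f\|_\infty$, and Lemma~\ref{lem:ac} allows us to pass to this limit.
\end{proof}

\begin{cor}[Locally bounded drifts]\label{cor:local}
Let Assumptions~\ref{as:A}--\ref{as:ND} hold and let $F\colon[0,T]\times H\to\Hh$ be Borel measurable and bounded on bounded sets. Then pathwise uniqueness holds for every initial value.
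\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $X$ be a solution with initial value $x$. For $N>\|x\|_H$ put $\sigma=\inf\{t:\|X_t\|_H\ge N\}\wedge T$ and $F_N(t,z)=F(t,z)1_{\{\|z\|_H\le N\}}$. Increase $L$ so that $F_N$ satisfies Assumption~\ref{as:F}, and choose $G_n$ for $F_N$ as in \eqref{eq:approx}. Let $Y^n\in\Y(x)$ solve \eqref{eq:class} with
\[
\phi_r=1_{\{r\le\sigma\}}F(r,X_r)+1_{\{r>\sigma\}}G_n(r,Y^n_r).
\]
This equation has Lipschitz continuous coefficients, so $Y^n=X$ on $[0,\sigma]$. Hence $\|\phi-F_N(\cdot,Y^n)\|_*\le\eta_n$, and by (ii) the processes $Y^n$ converge to the unique solution with drift $F_N$. Thus $X$ agrees with that solution on $[0,\sigma]$. Apply this to two solutions and let $N\to\infty$.
\end{proof}

\subsection{Non-uniqueness caused by multiplicative noise}

In this subsection $T=1$, and $H=U=L^2((0,1),\mathbb C)$ is regarded as a real Hilbert space. Let $A$ be the Neumann Laplacian, with real orthonormal eigenfunctions $e_k$ and eigenvalues $-\pi^2k^2$, $k\ge0$, and let $H_r$ be the fractional power spaces of $1-A$. We write $x=\sum_kx_ke_k$ with $x_k\in\mathbb C$, and $W=\sum_kW_ke_k$ with independent complex Brownian motions $W_k$. Here $|\cdot|$ is the modulus of a complex number.

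\begin{theorem}[The exponent $\frac12$ cannot be increased]\label{thm:counter}
Let $\theta\in(\frac12,1)$, $\Hc=H_{\theta/2}$ and $\Hh=H_{-\theta/2}$. There are a bounded Borel drift $F$ with values in $\mathbb Ce_0$ and orthogonal operators $O(t,x)$ on $H$ such that, with $B(t,x)=(1-A)^{-\theta/2}O(t,x)$, Assumptions~\ref{as:A}--\ref{as:F} hold for this $\theta$ and pathwise uniqueness fails for the initial value $0$.
\end{theorem}

With this $B$ and a Lipschitz continuous drift into $H$, the equation is well posed by the classical theory, because $\theta/2<\frac12$. With this $F$ and the constant coefficient $(1-A)^{-\theta/2}$, which has the same covariance as $B$, it is well posed by Theorem~\ref{thm:main} with $\Hh=H$. The construction uses infinitely many time intervals accumulating at zero, as does Tsirelson's example~\cite{Tsi}.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
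\emph{Step 1: the coefficients.} Define $\eta>0$ by $\theta=\frac12+2\eta$. For $n\ge1$ put
\[
t_n=1/n,\quad I_n=(t_{n+1},t_n],\quad\mu_n=\pi^24^n,\quad\omega_n=\mu_n^\theta,\quad M_n=\mu_n^{(1+\theta)/2-\eta}.
\]
Let $\iota_n=1$ for even $n$ and $\iota_n=\mathrm i$ for odd $n$. Let $\langle\cdot,\cdot\rangle$ be the Euclidean inner product on $\mathbb C$, and let $\chi(u)=\max\{-1,\min\{u,1\}\}$. For $t\in I_n$ put
\[
F(t,x)=\chi(M_n\operatorname{Re}x_{2^n})\,\iota_ne_0,
\]
and let $O(t,x)$ multiply the coordinate with index $2^n$ by $\exp(\mathrm i\omega_n\langle x_0,\iota_{n+1}\rangle)$ and fix the other coordinates. At $t=0$ let $F=0$ and let $O$ be the identity. Then
\[
\|B(t,x)-B(t,y)\|_{HS(U,\Hh)}\le\sqrt2\,(1+\mu_n)^{-\theta}\omega_n\|x-y\|_H\le\sqrt2\,\|x-y\|_H.
\]
The remaining assumptions hold with $\theta_0=\frac14$ and $B^+=O^*(1-A)^{\theta/2}$.

\emph{Step 2: reduction to a recursion.} For $t\in I_n$ put
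\begin{align*}
z_n(t)&=(1+\mu_n)^{-\theta/2}\int_0^{t_{n+1}}e^{-\mu_n(t-r)}\,dW_{2^n}(r),\\
\zeta_n(t)&=(1+\mu_n)^{-\theta/2}\int_{t_{n+1}}^te^{-\mu_n(t-r)}e^{\mathrm i\omega_n\langle W_0(r),\iota_{n+1}\rangle}\,dW_{2^n}(r).
\end{align*}
Suppose that $\F_{t_n}$-measurable real random variables $a_n$ tend to zero and satisfy
\begin{equation}\label{eq:rec}
a_n=a_{n+2}+\int_{I_n}\chi\Big(M_n\operatorname{Re}\big[z_n(t)+e^{\mathrm i\omega_na_{n+1}}\zeta_n(t)\big]\Big)dt,\qquad n\ge1.
\end{equation}
Such a sequence defines a solution $X$ starting from $0$, as follows. On $I_n$ take the integrand in \eqref{eq:rec}, multiplied by $\iota_ne_0$, as the mild drift, and rotate the noise in the coordinate $2^n$ by the angle $\omega_n(\langle W_0(t),\iota_{n+1}\rangle+a_{n+1})$. By \eqref{eq:rec} and $a_n\to0$, the coordinates of the resulting process satisfy, for $t\in I_n$,
\[
\langle X_0(t),\iota_{n+1}\rangle=\langle W_0(t),\iota_{n+1}\rangle+a_{n+1},\qquad X_{2^n}(t)=z_n(t)+e^{\mathrm i\omega_na_{n+1}}\zeta_n(t).
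\]
So its coefficients are $F(t,X_t)$ and $B(t,X_t)$. These identities also show that $X$ and $W$ determine $a_2,a_3,\dots$. It remains to construct two different sequences with the same $W$.

\emph{Step 3: propagation of a small difference.} In this step constants depend only on $\theta$ and, where indicated, on $p$. By L\'evy's characterization, $\zeta_n$ is a complex Ornstein--Uhlenbeck process independent of $\F_{t_{n+1}}$. Covering $I_n$ by intervals of length $1/\mu_n$ gives $\E\sup_{I_n}(|z_n|+|\zeta_n|)^p\le C_p\,\mu_n^{1-p(1+\theta)/2}$ for every $p\ge2$. Hence the event $\Omega_n=\{M_n\sup_{I_n}(|z_n|+|\zeta_n|)>1\}$ has probability at most $Cn^{-2}$.

Fix $m$. Put $\tilde a_{m+1}=\pi/\omega_m$, set all other $a_n$ and $\tilde a_n$ with $n>m$ equal to zero, and define $a_n$ and $\tilde a_n$ for $n\le m$ by \eqref{eq:rec}. Put $D_n=e^{\mathrm i\omega_n\tilde a_{n+1}}-e^{\mathrm i\omega_na_{n+1}}$, so that $|D_m|=2$. For $n\le m$ we have, outside $\Omega_n$,
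\[
\tilde a_n-a_n=\tilde a_{n+2}-a_{n+2}+g_n,\qquad g_n=M_n\operatorname{Re}\Big[D_n\int_{I_n}\zeta_n(t)\,dt\Big].
\]
Given $\F_{t_{n+1}}$, the variable $g_n$ is centered Gaussian with variance
\[
M_n^2|D_n|^2(1+\mu_n)^{-\theta}\mu_n^{-2}\int_0^{t_n-t_{n+1}}(1-e^{-\mu_nr})^2dr\ge C^{-1}|D_n|^2\mu_n^{-1-2\eta}n^{-2}.
\]
On $\{|D_n|\ge n^{-2}\}$ the conditional standard deviation of $\omega_{n-1}g_n$ is therefore at least $C^{-1}\mu_n^\eta n^{-3}$, which exceeds $1$ for large $n$. A Gaussian variable with variance at least $1$ has a uniformly bounded density modulo $2\pi$. So, for large $n\le m$,
\[
\P\big[|D_n|\ge n^{-2},\ |D_{n-1}|<(n-1)^{-2}\big]\le Cn^{-2}.
\]
Consequently there is $n_0$ such that, for all $m\ge n_0$,
\begin{equation}\label{eq:sep}
\P\big[|D_{n_0}|\ge n_0^{-2}\big]\ge\tfrac12.
\end{equation}

\emph{Step 4: passage to the limit.} We have $|a_n|,|\tilde a_n|\le t_n+\pi/\omega_m$. So the joint laws of $((W_k)_k,(a_n)_n,(\tilde a_n)_n)$ converge weakly along a subsequence of $m\to\infty$. Since the first marginal is fixed, the expectations of all bounded functions which are measurable in the first variable and continuous in the other two converge as well (see Jacod \& M\'emin~\cite{JM}). Therefore both limiting sequences satisfy \eqref{eq:rec}. They also satisfy $|a_n|,|\tilde a_n|\le t_n$ and \eqref{eq:sep}, because the event in \eqref{eq:sep} is closed.

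For each $m$ and $t$, the increments of $W$ after time $t$ are independent of the family formed by $W$ up to time $t$ and all $a_n,\tilde a_n$ with $t_n\le t$. This property passes to the limit. Thus $W$ is a Wiener process for the usual augmentation of the filtration generated by these families. Step 2 now gives two solutions with the same noise and the same initial value which differ with probability at least $\frac12$.
\end{proof}

\end{document}
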